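\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\def\lra{\longrightarrow}
\def\ra{\rightarrow}
\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\QQ{\mathbb Q}
\def\TT{\mathbb T}
\def\cA{\mathcal A}
\def\cG{\mathcal G}
\def\cJ{\mathcal J}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\s{\sigma}
\def\om{\omega}
\def\tV{\widetilde V}

\newcommand\proof{{\noindent {\em Proof}.}\hspace{2mm}}
\newcommand\qed{{\hfill $\Box$}}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}
\title{Modular forms and integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\footnotetext[1]{\ MSC 14J42, 11F55, 14D07, 14K30}
\begin{abstract}
We prove that the rational curves of degree one through a very general point
of an orthogonal modular variety, in general position with respect to its
branch locus, form the base of an algebraic completely integrable system.
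When the algebra of modular forms is free, with generators of weights
$k_0,\ldots,k_n$, we compactify this system to an irreducible symplectic
variety of dimension $2(k_0+\cdots+k_n-2)$.
\end{abstract}

\section{Introduction}

The Jacobians of the smooth curves in a complete linear system on a K3
surface are the fibers of a Lagrangian fibration, or algebraic completely
integrable system \cite{beau1}. Iliev and Manivel found that one can also go
up in dimension. For a general K3 surface of genus at most ten, the
intermediate Jacobians of the prime Fano threefolds containing it form an
integrable system \cite{IM1}. Markushevich extended this to other Fano
threefolds by Hodge theory \cite{Mar}. In the same way a cubic fourfold gives
two systems, one from its hyperplane sections \cite{DM} and one from the
cubic fivefolds containing it \cite{IM2}.

Such a system may compactify to an {\it irreducible symplectic variety}.
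This is a projective variety with canonical singularities and a symplectic
form on its smooth locus, such that this form generates the algebra of
reflexive forms on every quasi-\'etale cover. These varieties are the
hyperk\"ahler factors in the decomposition theorem of \cite{HP}. The
hyperplane sections of a cubic fourfold lead to a smooth one, of O'Grady's
type \cite{LSV}. A classification of the smooth ones with $b_2\ge 5$ has been
announced \cite{JS}, but the singular ones are far less understood. A general
tool for producing them is the following criterion of Sacc\`a \cite{Sac},
see also \cite{LLX}:

\medskip\noindent
(S) {\it Let $X_0$ be a smooth quasi-projective symplectic variety, whose
symplectic form is regular on a smooth compactification. Suppose that $X_0$
maps to a normal projective variety $B$, with connected projective general
fibers, and that the image misses no divisor of $B$. Then $X_0$ is an open
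subset of a projective symplectic variety.}

\medskip
Liu, Liu and Xu applied it to cubic fivefolds, and obtained an irreducible
symplectic variety of dimension $42$ fibered over a weighted projective space
\cite{LLX}. Other examples with such bases, of dimension at most $20$, were
constructed by Carini \cite{Car}. The use of (S) meets two difficulties. Few
candidates for $X_0$ are known, and for each of them the symplectic form has
to be controlled over the boundary, which has been done by studying the
degenerations of the underlying varieties.

\medskip
In this paper we dispense with the underlying varieties, and start from an
arithmetic group $\Gamma$ acting on a symmetric domain of type $O(2,n)$.
We call a {\it line} on the quotient a rational curve on which the Hodge
bundle has degree one, and which is in general position with respect to the
branch locus. A pencil of anticanonical sections of a Fano threefold is the
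model for this notion. In \S 2 we attach an abelian variety to every line,
and we prove (Theorem \ref{integrable}):

\medskip
{\it On any orthogonal modular variety, the Jacobians of the lines through a
very general point form an algebraic integrable system.}

\medskip\noindent
The four systems recalled above appear in this way, as factors, on the
moduli spaces of K3 surfaces and of cubic fourfolds.

In \S 3 we turn to the groups whose algebra of modular forms is a polynomial
ring. The first example is due to Igusa. More than $150$ are known if poles
are allowed on a hyperplane arrangement, see \S 3.1. For these groups the
lines through a point fill an open subset of a weighted projective space,
see \S 3.2. The key step is Proposition \ref{estimate} in \S 3.3. It bounds a
first order deformation of a line by the variation of its periods, uniformly
up to the boundary. In \S 4.1 we deduce from this inequality that the
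symplectic form stays nondegenerate over every boundary divisor, without
having to know how the lines degenerate there. We compactify in \S 4.2,
following the proof of (S), and compute invariants in \S 4.3. This gives our
main result, Theorem \ref{main}:

\medskip
{\it Every free algebra of modular forms of type $O(2,n)$, $n\ge 3$, with
generators of weights $k_0,\ldots,k_n$, gives rise to irreducible symplectic
varieties of dimension $2(k_0+\cdots+k_n-2)$, with a Lagrangian fibration over
a weighted projective space. The very general one has $b_2\ge n+4$, with
equality if the weights are even.}

\medskip
For example, a very general principally polarized abelian surface gives a
variety of dimension $60$ with $b_2=7$. The even unimodular lattice of
signature $(2,10)$ gives varieties of dimension $480$ with $b_2=14$.

These varieties cannot be smoothed, so we get no new symplectic manifold.
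We distinguish many of them from each other, but we have not compared them
with all the terminalizations of finite quotients. We also do not prove that
the system of lines can be compactified on an arbitrary modular variety.
It would be interesting to know whether this is the case.

\section{Jacobians of lines on modular varieties}

Let $\Lambda$ be a lattice of signature $(2,n)$, with $n\ge 3$. Let $\cA$ be
one of the two components of the cone
$$\{\om\in\Lambda_\CC,\quad (\om,\om)=0,\quad (\om,\bar\om)>0\},$$
and $\Gamma$ a subgroup of finite index in the group of isometries of
$\Lambda$ preserving $\cA$. We allow ourselves to remove from $\cA$ finitely
many $\Gamma$-orbits of rational hyperplanes, without changing the notation.
The quotient $Y=\cA/\Gamma$ is a normal algebraic variety of dimension $n+1$,
the cone over the modular variety \cite{BB}. We let $s\in\CC^*$ act by
$\om\mapsto s^{-1}\om$, so that a modular form of weight $k$ is a function of
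degree $k$ on $Y$.

The stabilizers in $\Gamma$ of the points of $\cA$ are finite, and a
nontrivial element that fixes a hypersurface is a reflection. Let
$Y_0\subset Y_1\subset Y$ be the open sets where the stabilizer is trivial,
respectively generated by at most one reflection. Then $Y_1$ is smooth, its
complement has codimension at least two, and $\Delta=Y_1-Y_0$ is a smooth
divisor.

The lattice $\Lambda$ defines on $Y_0$ a $\CC^*$-equivariant polarized
variation of Hodge structure $\TT$ of weight two, with $F^2=\CC\om$ and
$F^1=\om^\perp$. We regard $\om$ as a nowhere vanishing section of $F^2$.
Since the tangent space to $\cA$ at $\om$ is $\om^\perp$, the derivative of
this section is an isomorphism
\begin{equation}\label{torelli}
\nabla\om : TY_0\stackrel{\sim}{\lra}F^1.
\end{equation}

Fix a point $m\in Y_0$, and denote by $\Lambda_m$ the fiber of $\TT_\QQ$ at
$m$. A {\it line through $m$} is a $\CC^*$-equivariant morphism
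$$f:\CC^2-\{0\}\lra Y_1,\qquad f(1,0)=m,$$
transverse to $\Delta$. The lines through $m$ form a scheme $L_m$, which may be
empty. The stabilizer $G$ of $(1,0)$ in $GL_2$ acts on $L_m$.

Let $t$ be the coordinate of the point $(t:1)$ of $\PP^1$. For a line $f$, the
variation $f^*\TT$ descends to a variation $\TT_f$ on the complement in
$\PP^1$ of $N$ points. Its local monodromies are reflections, and its fiber at
$\infty$ is $\Lambda_m$. Since $\om\circ f$ is homogeneous of degree $-1$,
multiplying it by linear forms identifies $F^2$ with $\cO(1)$. We write
$\om(t)=\om(f(t,1))$ and
$$\Omega=\om(t)\,dt.$$
This form has a simple pole at $\infty$, whose residue $-\om(m)$ does not
depend on $f$. The formation of $\TT_f$ and $\Omega$ is $G$-equivariant.

The product of the $N$ reflections is trivial, so $N$ is even. It is positive,
since otherwise $\om(t)$ would be a nonzero entire function vanishing at
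infinity. Let $\rho:C\ra\PP^1$ be the double cover branched at the $N$ points.
Then $\TT_f$ pulls back to a variation defined on the whole of $C$. We denote
by $+$ the invariants under the covering involution, and we set
$$V_f=H^1(C,\TT_{f,\QQ})^+,\qquad \tV_f=H^1(C-\rho^{-1}(\infty),\TT_{f,\QQ})^+.$$
Thus $V_f=H^1(\PP^1,j_*\TT_{f,\QQ})$, where $j$ is the inclusion of the
complement of the branch points. We endow it with the lattice coming from
integral cohomology. By a theorem of Deligne (see \cite{Zuc}), $V_f$ is a Hodge
structure of weight three, polarized by the cup product $Q$. Its Hodge
filtration comes from the de Rham complex, whose spectral sequence degenerates
at $E_1$. The same holds for the mixed Hodge structure $\tV_f$, with logarithmic
poles over $\infty$.

\begin{lemm}\label{hodge}
Let $f$ be a line through $m$. Suppose that $m$ is very general, or that $Y$ is
open in an affine space on which $\CC^*$ acts linearly with positive weights.
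Then:
\begin{enumerate}
\item $V_f$ has dimension $N-2(n+2)$ and Hodge types $(2,1)$ and $(1,2)$.
\item There is an exact sequence $0\ra V_f\ra\tV_f\ra\Lambda_m(-1)\ra 0$, and
$F^3\tV_f$ is spanned by the class $[\Omega]$.
\item $L_m$ is smooth at $f$, and the Gauss--Manin derivative
$\theta=\nabla[\Omega]$ fits into an exact sequence
$$0\lra Lie(G)\lra T_fL_m\stackrel{\theta}{\lra}F^2V_f\lra 0.$$
\end{enumerate}
\end{lemm}

\proof A line is a section, with prescribed value at $\infty$, of the bundle
$((\CC^2-\{0\})\times Y_1)/\CC^*$ over $\PP^1$. Let $E$ be the normal bundle of
this section, twisted by $\cO(-\infty)$. Then $T_fL_m=H^0(E)$, and $L_m$ is smooth
at $f$ if $H^1(E)=0$. We claim that $v\mapsto\nabla_v\om\,dt$ defines an
isomorphism
\begin{equation}\label{E}
E\simeq\rho_*(F^1\otimes K_C)^+.
\end{equation}
At an ordinary point this is (\ref{torelli}). Near $\infty$, put $u=1/t$ and
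$\tilde\om(u)=\om(f(1,u))$. Then
$\nabla_v\om\,dt=-u^{-1}\nabla_v\tilde\om\,du$, and the factor $u^{-1}$ accounts
for the twist. Near a branch point, choose coordinates $y,y_1,\ldots,y_n$ on
$\cA$ such that the reflection changes only the sign of $y$. By transversality,
$y$ is a coordinate on $C$ and $z=y^2$ a coordinate on $\PP^1$. The vector fields
$\partial/\partial z$ and $\partial/\partial y_i$ form a frame of $E$. Up to a
unit they are sent to
$$\frac{\partial\om}{\partial y}\,dy,\qquad
2y\,\frac{\partial\om}{\partial y_i}\,dy,$$
and these form a frame of the invariant sections of $F^1\otimes K_C$. This
proves (\ref{E}).

The involution acts trivially on the fibers of $F^2$ at the ramification
points. So $(\rho_*F^2)^+=\cO(1)$ and $\rho_*(F^2\otimes K_C)^+=\cO(-1)$. It
follows that $F^3V_f=H^0(\cO(-1))=0$, which gives the Hodge types, and that
$F^3\tV_f=\CC[\Omega]$. The next step of the Hodge filtration is computed by the
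complex $\nabla:\cO(1)\ra E$. A nonzero flat section has no zeros, so $\nabla$ is
injective on $H^0(\cO(1))$. We get
\begin{equation}\label{F2}
0\ra H^0(\cO(1))\stackrel{\nabla}{\ra}H^0(E)\ra F^2V_f\ra 0,\qquad
H^1(E)=F^2H^2(C,\TT_{f,\CC})^+.
\end{equation}

Let $I=H^0(C,\TT_{f,\QQ})^+$. This is a Hodge substructure of $\Lambda_m$, and we
have just seen that $F^2I=0$. So $I$ has type $(1,1)$, and by Poincar\'e duality
$H^1(E)=I_\CC^*$. If $m$ is very general, $\Lambda_m$ has no nonzero Hodge
class, so $I=0$. If $Y$ is open in an affine space with weights $k_i>0$, then
$E=\bigoplus\cO(k_i-1)$, so $H^1(E)=0$. In both cases $I$, $H^1(E)$ and
$H^2(C,\TT_{f,\QQ})^+$ all vanish. This gives the smoothness of $L_m$ and the
exact sequence in 2. The dimension of $V_f$ follows from
$\chi(\PP^1,j_*\TT_f)=2(n+2)-N$.

The image of $H^0(\cO(1))$ in (\ref{F2}) is spanned by $\om'dt$ and $(t\om)'dt$,
so it is the image of $Lie(G)$. Finally, a class in $\tV_f$ is determined by its
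periods on the cycles with coefficients in $\TT_f$ that avoid $\infty$ and the
branch points. Differentiating the periods of $\Omega$ under the integral sign,
we see that $\nabla_v[\Omega]$ is the class of $\nabla_v\om\,dt$. So $\theta$ is
the surjection in (\ref{F2}). \qed

\medskip
We can now define the {\it Jacobian} of the line $f$ as the polarized abelian
variety
$$J(f)=V_{f,\CC}/(F^2V_f+V_{f,\mathbb Z}).$$
By the lemma, $L_m/G$ is an orbifold whose dimension at $f$ is that of $J(f)$.

\begin{theo}\label{integrable}
Under the hypotheses of Lemma \ref{hodge}, the family of Jacobians
$\cJ\ra L_m/G$ is an algebraic completely integrable system.
\end{theo}

\proof Once Lemma \ref{hodge} is known, the argument is that of \cite{DM} and
\cite{Mar}, see also \cite{Beck}. Let $S$ be a variety \'etale over $L_m/G$. Since
$F^2V$ is maximal isotropic for $Q$, the map $x\mapsto Q(\theta(\cdot),x)$ is an
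isomorphism from the bundle $V/F^2V$ to $T^*S$. The residue of $\Omega$ is
constant, so locally $[\Omega]$ is the sum of a flat section of $\tV$ and a
holomorphic section $a$ of $V$. A flat section $x$ of $V$ is then sent to the
closed form $d\,Q(a,x)$. Translations by closed forms preserve the canonical
symplectic form of $T^*S$. This form therefore descends to a symplectic form $\s$
on $\cJ$, for which the fibers and the zero section are Lagrangian. The family
$\cJ$ is algebraic because it is polarized, and $\s$ is algebraic by Lemma
\ref{extend} below. \qed

\medskip
Note for later use that multiplication by an integer $r$ on $\cJ$ satisfies
$[r]^*\s=r\s$.

\medskip\noindent {\bf Example}.
Let $W$ be a prime Fano threefold of genus $p$. Let $s_0-ts$ be a Lefschetz pencil
of anticanonical sections, whose member $s=0$ is smooth, and let $C_0$ be its base
curve. The residue of the meromorphic $3$-form $(s_0-ts)^{-1}$ is a nonzero
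$2$-form on the member with parameter $t$. Its periods define an equivariant map
from $\CC^2-\{0\}$ to the cone over the moduli space of K3 surfaces of genus $p$.
This map is a line provided that no member has a nontrivial polarized symplectic
automorphism. In that case $V_f=H^3(W)\oplus H^1(C_0)(-1)$, so $J(f)$ is isogenous
to $J(W)\times J(C_0)$. The two factors are the fibers of the systems of
\cite{IM1} and \cite{beau1}. For a quartic threefold, Lemma \ref{hodge} gives
$N=2(30+3+21)=108$, the degree of the dual hypersurface.

In the same way, a general pencil of hyperplane sections of a general cubic
fivefold is a line in the moduli space of cubic fourfolds, with $N=96$. Its
Jacobian has dimension $26=21+5$, and the two factors are the fibers of the
systems of \cite{IM2} and \cite{DM}. We shall not use these examples.

\section{Lines and free algebras of modular forms}

From now on we make the following assumption:

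\medskip\noindent
(F) {\it $Y$ is a $\CC^*$-stable open subset of $\CC^{n+1}$, on which $\CC^*$ acts
with positive weights $k_0,\ldots,k_n$, and its complement has codimension at
least two.}

\medskip\noindent
The point $m\in Y_0$ is arbitrary, and we set $g=k_0+\cdots+k_n-2$.

\subsection{Free algebras}

By \cite{BB}, the full quotient $Y$ is open in the spectrum of the algebra of
modular forms for $\Gamma$, and its complement is the cone over the cusps, of
dimension at most two. So (F) holds whenever this algebra is freely generated by
forms of weights $k_0,\ldots,k_n$. The same is true for forms with poles on an
arrangement satisfying the condition of Looijenga, which makes the boundary of
codimension at least two, see Corollary 7.5 in \cite{Loo} and \S 2 in \cite{WW2}.
This is what we mean by a {\it free algebra}. The weights are all even if and
only if $-1\in\Gamma$.

Igusa proved that the Siegel modular forms of genus two and even weight are
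freely generated in weights $4,6,10,12$ \cite{Igu}. Vinberg obtained further
examples from families of K3 surfaces \cite{Vin}. Wang and Williams gave a uniform
construction of $25$ free algebras, indexed by the root systems
$$A_1,\ldots,A_7,\quad B_2,B_3,B_4,\quad C_3,\ldots,C_8,\quad D_4,\ldots,D_8,\quad
E_6,\ E_7,\ F_4,\ G_2,$$
with $n$ equal to the rank plus two \cite{WW1}. The case of $E_8$, where $\Lambda$
is even unimodular of signature $(2,10)$, is due to Hashimoto and Ueda \cite{HU}.
Wang and Williams also constructed $147$ free algebras with poles on
arrangements, fourteen of which have an empty arrangement and belong to the
previous list \cite{WW2}. The largest value of $n$ among them is $13$, with
$g=127$.

The table lists the root systems above for which all the weights are even.
The last two columns give the invariants of the symplectic variety $X_m$ of
Theorem \ref{main}, for $m$ very general.

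$$\begin{array}{lclcc}
 & n & k_0,\ldots,k_n & \dim X_m & b_2\\
 &&&&\\
A_1 & 3 & 4,6,10,12 & 60 & 7\\
B_2 & 4 & 4,6,8,10,12 & 76 & 8\\
G_2 & 4 & 4,6,10,12,18 & 96 & 8\\
B_3 & 5 & 4,6,6,8,10,12 & 88 & 9\\
C_3 & 5 & 4,6,8,10,12,18 & 112 & 9\\
B_4 & 6 & 4,4,6,6,8,10,12 & 96 & 10\\
D_4 & 6 & 4,6,8,8,10,12,18 & 128 & 10\\
C_4 & 6 & 4,6,8,10,12,16,18 & 144 & 10\\
F_4 & 6 & 4,6,10,12,16,18,24 & 176 & 10\\
C_5 & 7 & 4,6,8,10,12,14,16,18 & 172 & 11\\
D_6 & 8 & 4,6,6,8,10,12,14,16,18 & 184 & 12\\
C_6 & 8 & 4,6,8,10,12,12,14,16,18 & 196 & 12\\
C_7 & 9 & 4,6,8,10,10,12,12,14,16,18 & 216 & 13\\
E_7 & 9 & 4,6,10,12,14,16,18,22,24,30 & 308 & 13\\
D_8 & 10 & 4,4,6,8,10,10,12,12,14,16,18 & 224 & 14\\
C_8 & 10 & 4,6,8,8,10,10,12,12,14,16,18 & 232 & 14\\
E_8 & 10 & 4,10,12,16,18,22,24,28,30,36,42 & 480 & 14
\end{array}$$

\subsection{The space of lines through a point}

Let $Z$ be the affine space of tuples $f=(f_0,\ldots,f_n)$ of binary forms of
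degrees $k_0,\ldots,k_n$, such that $f(1,0)=m$. Let $B$ be the weighted projective
space of dimension $g$ whose weights are
$$1,\ldots,k_0,\quad 1,\ldots,k_1,\quad\ldots,\quad 1,\ldots,k_n,$$
with one of the weights $1$ omitted. Denote by $B_1\subset B$ the open set over
which the action of $\CC^*$ is free. The weight $1$ occurs $n$ times, so the
complement of $B_1$ has codimension at least $n$. In particular $B_1$ is simply
connected.

\begin{prop}\label{base}
$L_m$ is a dense open subset of $Z$. A dense open subset of $Z$ is a principal
$G$-bundle over $B_1$.
\end{prop}

\proof The evaluation map
$$ev:Z\times\CC\lra\CC^{n+1},\qquad (f,t)\mapsto f(t,1),$$
is a trivial bundle of affine spaces, as one sees by varying the constant terms.
The complement of $Y_1$ in $\CC^{n+1}$ has codimension at least two. So the general
$f$ avoids this complement, and it is transverse to $\Delta$ by generic smoothness.
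Both conditions are open, because $\PP^1$ is proper.

Choose $i$ such that $m_i\ne 0$. The unipotent subgroup of $G$ acts by translations
in $t$. Each of its orbits meets exactly once the hyperplane $Z_0\subset Z$ where the
coefficient of $t^{k_i-1}$ in $f_i(t,1)$ vanishes. The diagonal subgroup of $G$ acts
on $Z_0$, with weight $a$ on the coefficient of $t^{k_l-a}$ in $f_l(t,1)$. So $Z_0$
is the affine cone over $B$. \qed

\medskip
We fix a dense open subset $S\subset B_1$ whose points correspond to lines, and we
shrink it so that $B-S$ contains a divisor. Theorem \ref{integrable} gives an
integrable system $\pi:\cJ\ra S$.

\subsection{Bounding a deformation by its periods}

We denote by $\|\cdot\|$ the Hodge norms, and by $|\cdot|$ a fixed Euclidean norm
on the vector space underlying $Z$. In the next statement the compact set $K$ may
contain tuples that are not lines, however degenerate.

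\begin{prop}\label{estimate}
Let $K\subset Z$ be compact. There is a constant $c$ with the following property.
For every line $f\in K$ and every $v\in T_fZ$, there is a vector $v'$ tangent to the
$G$-orbit of $f$ such that
$$|v+v'|\le c\,\|\theta(v)\|.$$
\end{prop}

\proof All the constants $c_i$ below are positive and depend only on $K$.

We first bound $\om$ from below. The Levi form of $-\log(\om,\bar\om)$ on $\cA$,
evaluated on a vector $x\in F^1$, equals
$-(x^{1,1},\overline{x^{1,1}})/(\om,\bar\om)\ge 0$. So this function descends to a
plurisubharmonic function on $Y$. Such functions extend across analytic subsets of
codimension two, so it is bounded above on the bounded subsets of $Y$. The values of
the tuples $f\in K$ on the unit sphere of $\CC^2$ are bounded. Therefore, for every
line $f\in K$, the Hodge metric on $F^2=\cO(1)$ is at least $c_1$ times the
Fubini--Study metric.

By Lemma \ref{hodge}, $\theta(v)$ is the class of the invariant form
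$\varphi=\nabla_v\om\,dt$ on $C$. Let $\eta$ be the harmonic representative of this
class. Its $L^2$ norm is $\|\theta(v)\|$, up to a universal factor. Both $\varphi$
and $\eta$ lie in the step $F^2$ of the smooth de Rham complex, whose differential is
strict \cite{Zuc}. Hence
$$\eta=\varphi+\nabla\psi$$
for some smooth section $\psi$ of the line bundle $F^2$ on $C$. After averaging we
may suppose that $\psi$ is invariant. Since $\varphi$ is a $(1,0)$-form, the
$(0,1)$-part of $\eta$ is $\bar\partial\psi$.

Now view $\psi$ as a section of $\cO(1)$ on $\PP^1$. It is continuous, and it is of
Sobolev class $W^{1,2}$ by the conformal invariance of the $L^2$ norm of $1$-forms.
By the first step, the $L^2$ norm of $\bar\partial\psi$ for the Fubini--Study metric
is at most $c_2\|\theta(v)\|$. We apply the elliptic estimate for $\bar\partial$ on
$\cO(1)$ with this metric, which does not depend on $f$. It provides
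$\psi_0\in H^0(\cO(1))$ such that
$$\|\psi-\psi_0\|_{W^{1,2}}\le c_3\|\theta(v)\|.$$
By (\ref{F2}), $\nabla\psi_0$ corresponds to a vector $v'$ tangent to the orbit. The
form attached to $w=v+v'$ is then
$$\nabla_w\om\,dt=\eta-\nabla(\psi-\psi_0).$$

Finally we restrict this identity to a neighbourhood of $\infty$. Choose a small
closed ball in $Y_0$ centered at $m$, and a lift of it to $\cA$. There is a disc
$D=\{|u|<\epsilon\}$ such that $f(1,u)$ lies in this ball for all $u\in D$ and all
$f\in K$. Over $D$, the function $\tilde\om(u)$ and its derivative are uniformly
bounded. Moreover the Hodge metric is uniformly equivalent to a constant one, and
(\ref{torelli}) has a bounded inverse. The right hand side of the identity therefore
has $L^2$ norm at most $c_4\|\theta(v)\|$ on $D$, and we get
$$\int_D|u^{-1}w(1,u)|^2\le c_5\|\theta(v)\|^2.$$
But $u^{-1}w(1,u)$ is a tuple of polynomials of bounded degrees, whose coefficients
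are the coordinates of $w$. All norms on this space are equivalent, and the
proposition follows. \qed

\section{Modular integrable systems}

We now check the two hypotheses of (S), and then study the compactification.

\subsection{The symplectic form at the boundary}

We shall use the following standard facts \cite{Sch}. Let $D$ be a boundary divisor
of a normal compactification of $S$, with equation $z$ near a general point. After a
base change $z=\zeta^e$, the monodromy of $V$ around $D$ is unipotent. Then $\cJ$
extends to a semi-abelian scheme $\cG$. Its Lie algebra is $\bar V/\bar F^2$, where
the bar denotes Deligne's canonical extension, and the dual of this bundle is
$\bar F^2$. The Hodge norms of the sections of $\bar V$ grow at most like a power of
$|\log|z||$.

The first lemma does not use (F). It holds for any $S$ as in the proof of Theorem
\ref{integrable}.

\begin{lemm}\label{extend}
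The form $\s$ extends to a holomorphic form on every smooth compactification
$\bar\cJ$ of $\cJ$.
\end{lemm}

\proof We first show that $\s$ extends to $\cG$. The variation of mixed Hodge
structure $\tV$ is a direct image of a polarized variation under an algebraic map, so
it is admissible \cite{Sai,Kas}. In particular its Hodge bundles extend to the
canonical extension, compatibly with the exact sequence of Lemma \ref{hodge}. The
residue thus maps $\bar F^3\tV$ isomorphically to the constant line $\CC\om(m)$, and
$[\Omega]$ extends holomorphically. Hence $\theta=\nabla[\Omega]$ is a $1$-form with
values in $\bar F^2V$, with at most a logarithmic pole.

Let $\nu$ be the logarithm of the monodromy. The residue of $\theta$ is a multiple of
$\nu[\Omega]$, computed in the limit mixed Hodge structure. The weights of this limit
are $2,3,4$ on $V$, and $4$ on $\Lambda_m(-1)$. So the image of $\nu$ lies in the part
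of weight two. This part has type $(1,1)$, since $V$ has only the Hodge types $(2,1)$
and $(1,2)$. It therefore meets $F^2$ trivially, and the residue vanishes. We conclude
that $\theta$ defines a holomorphic map from $Lie\,\cG$ to the cotangent bundle of the
base. Pulling back the canonical form extends $\s$ to $\cG$.

Now let $P$ be a prime divisor of $\bar\cJ$ disjoint from $\cJ$. It does not dominate
$S$. So it dominates a boundary divisor $D$ of a suitable compactification of $S$.
Make the base change $z=\zeta^e$, normalize, and let $U$ be a neighbourhood of a general
point of a divisor $P'$ above $P$. The pull-back of $\cG$ to $U$ is semi-abelian, so
along $P'$ it is the identity component of the N\'eron model. Therefore a nonzero
multiple $rx$ of the tautological point $x:U-P'\ra\cG$ extends to $U$. Then
$r\,x^*\s=(rx)^*\s$ is holomorphic on $U$. Taking the trace, we see that $\s$ is
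holomorphic at the general point of $P$. The lemma follows by Hartogs' theorem. \qed

\medskip
Let $D$ be a prime divisor of $B$ contained in $B-S$. Let $\cN$ be the identity component
of the N\'eron model of $\cJ$ along $D$, spread out over a neighbourhood of the generic
point of $D$. We denote by $\cN_D$ the irreducible divisor of $\cN$ that lies over $D$.

\begin{prop}\label{nondeg}
The form $\s$ is nondegenerate at the general point of $\cN_D$.
\end{prop}

\proof By Lemma \ref{extend}, $\s$ is regular on the smooth variety $\cN$. The zero section
and the fibers are isotropic. Along the zero section, $\s$ is thus given by a morphism
$$\theta:TB\lra(Lie\,\cN)^*,$$
which is an isomorphism outside $D$. It is enough to prove that it is surjective near a
general point $b$ of $D$.

By Theorem 4.2 of \cite{Edi}, the N\'eron model is the $\mu_e$-fixed part of the Weil
restriction of the N\'eron model after the base change $z=\zeta^e$. So
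$Lie\,\cN=(Lie\,\cG)^{\mu_e}$. Choose a frame of eigenvectors $\xi_i$ of $Lie\,\cG$, with
dual frame $\alpha_i$. Then $Lie\,\cN$ has a frame $\zeta^{a_i}\xi_i$ with $0\le a_i<e$, and
the dual frame is $\zeta^{-a_i}\alpha_i$. The norms of the $\alpha_i$ grow at most
logarithmically. Hence every local section $\alpha$ of $(Lie\,\cN)^*$ satisfies
$$\|\alpha\|=o(|z|^{-1}).$$

The point $b$ belongs to $B_1$. Apply Proposition \ref{estimate} to the image of a compact
neighbourhood of $b$ under a local section of the principal bundle of Proposition
\ref{base}. For any Hermitian metric on $B$ near $b$, we get a constant $c$ such that
$|v|\le c\|\theta(v)\|$ for all the vectors $v$ tangent to $S$ near $b$. So the vector field
$\theta^{-1}(\alpha)$, which is holomorphic outside $D$, has length $o(|z|^{-1})$. It
therefore extends holomorphically across $D$. \qed

\subsection{The compactification}

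The first half of the next proof adapts the argument by which (S) is proved in
\cite{Sac} and \cite{LLX}. The second half is close to the proof of the irreducibility
criterion of \cite{LLX}.

\begin{prop}\label{compact}
There is a $\QQ$-factorial irreducible symplectic variety $X_m$, containing $\cJ$ as an open
subset, such that $\pi$ extends to a Lagrangian fibration $X_m\ra B$. The prime divisors of
$X_m$ disjoint from $\cJ$ are the closures of the $\cN_D$.
\end{prop}

\proof Choose a smooth projective compactification $\bar\cJ\ra B$, whose boundary has simple
normal crossings and includes all the divisors $\cN_D$. Let $R$ be the sum of the other
boundary components. By Lemma \ref{extend} and Proposition \ref{nondeg}, the divisor of
$\s^g$ is effective and supported on $R$. So $K_{\bar\cJ}+\frac12R$ is $\QQ$-linearly
equivalent to an effective divisor $M$ with support $R$.

This divisor is very exceptional over $B$: it is vertical, and each prime divisor of $B$ is
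the image of a prime divisor not contained in it. By Theorem 1.8 of \cite{Bir}, a minimal
model program over $B$ for the klt pair $(\bar\cJ,\frac12R)$ then terminates with a model $X_m$
on which $M$ has been contracted. Nothing is modified outside $R$. The variety $X_m$ is
projective, $\QQ$-factorial and klt. The form $\s^g$ trivializes its canonical sheaf. So its
singularities are canonical, and $\s$ is symplectic on its smooth locus. Note that above each
prime divisor of $B$ there is exactly one prime divisor of $X_m$ dominating it, and that it
has multiplicity one.

By Theorem 1.5 of \cite{HP}, there is a quasi-\'etale cover $X'\ra X_m$ which is a product of
an abelian variety, of Calabi--Yau varieties and of irreducible symplectic varieties. We
discard the factors of dimension zero. Only the abelian factor can carry $1$-forms. So $\s$ is
a sum of symplectic forms on the factors, and there is no Calabi--Yau factor of dimension
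greater than two. In the Stein factorization $X'\ra B'\ra B$, the map $B'\ra B$ is unramified
in codimension one, by the preceding remark on multiplicities. Since $B_1$ is smooth and simply
connected, $B'=B$.

At most one factor of $X'$ is irregular. So the pull-back of a very ample line bundle of $B$ is
an exterior product of globally generated line bundles. It follows that $X'\ra B$ is a product
of fibrations, one on each factor. None of them is constant, since the general fiber is
isotropic. As $B$ has Picard number one, there is only one factor. It is not abelian, since
then $B$ would be abelian too. So $X'$ is irreducible symplectic. Every quasi-\'etale cover of
$X_m$ is dominated by a quasi-\'etale cover of $X'$, hence $X_m$ is irreducible symplectic as
well. \qed

\subsection{Periods and singularities}

The second cohomology group of $X_m$ is a pure Hodge structure. It carries the
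Beauville--Bogomolov form $q$, which satisfies the Fujiki relation
$\int\alpha^{2g}=c\,q(\alpha)^g$ with $c>0$, see \cite{BL,Schw}.

\begin{prop}\label{H2}
For $m$ very general, $H^2(X_m,\QQ)$ contains $\Lambda_m\oplus\QQ(-1)^2$ as a Hodge
substructure. If $-1\in\Gamma$, they are equal.
\end{prop}

\proof The variety $X_m$ is $\QQ$-factorial with rational singularities. So the second rational
cohomology group of a resolution is the direct sum of $H^2(X_m,\QQ)$ and of the span of the
exceptional divisors (\cite{KM}, 12.1). Hence the restriction
$H^2(X_m,\QQ)\ra W_2H^2(\cJ,\QQ)$ is surjective, and its kernel is spanned by the classes of the
$\cN_D$. These are all positive multiples of $\ell=\pi^*c_1(\cO_B(1))$.

The eigenspaces of the multiplication maps split the Leray filtration, so that
$$H^2(\cJ,\QQ)=H^2(S,\QQ)\oplus H^1(S,V(1))\oplus H^0(S,R^2\pi_*\QQ)$$
as mixed Hodge structures. We compute the lowest weight part of each summand. For the first it
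is zero, since $S$ is rational and its Picard group is finite.

The last summand is pure, and it is the image of $H^2(X_m,\QQ)$ in the cohomology of a general
fiber $A$. It has dimension one, by an argument of Matsushita. Indeed, let $h$ be an ample class
and $\alpha$ a rational class with $q(\alpha,\ell)=0$. Since $q(\ell)=0$, the coefficient of $x^g$
in $q(x\ell+y\alpha+h)^g$ does not depend on $y$. The Fujiki relation then gives
$\int_A\alpha h^{g-1}=\int_A\alpha^2h^{g-2}=0$. As $A$ is Lagrangian, $\alpha_{|A}$ has type
$(1,1)$, and it vanishes by the Hodge index theorem.

There remains $H=W_4H^1(S,V)$. The sequence of Lemma \ref{hodge} gives a connecting morphism of
Hodge structures
$$\partial:\Lambda_m(-1)\lra H.$$
Suppose that $\partial=0$. Then the flat sections of $\tV$ surject onto $\Lambda_m(-1)$. They form
a constant mixed Hodge substructure, by the theorem of the fixed part \cite{SZ}. So some flat
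section of $F^3\tV$ has the same residue as $\Omega$. It must be $[\Omega]$, which contradicts
$\theta\ne 0$. Since $\Lambda_m$ is simple for $m$ very general, $\partial$ is injective. The Hodge
structure $H^2(X_m,\QQ)$ is semisimple, so this proves the first assertion.

Suppose now that $-1\in\Gamma$. We must show that $\dim H\le n+2$. The group $G$ is connected, so
$H^1(S,V)$ injects into the cohomology of the preimage of $S$ in $Z$. A class of lowest weight
there comes from the intersection cohomology of any compactification, and in particular from
$IH^1(Z,V)$. So it is enough to bound the dimension of this last group.

The variations $\TT_f$ glue to a variation $\TT'$ on an open subset of $Z\times\PP^1$ that contains
$Z\times\{\infty\}$, where it is constant. By the decomposition theorem \cite{Sai} for the
projection to $Z$, the group $IH^1(Z,V)$ is a direct summand of $IH^2(Z\times\PP^1,\TT'_\QQ)$. We
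have the Gysin sequence
$$\Lambda_m(-1)\lra IH^2(Z\times\PP^1,\TT'_\QQ)\lra IH^2(Z\times\CC,\TT'_\QQ).$$
On $Z\times\CC$ we have $\TT'=ev^*\TT$, and $ev$ is a trivial bundle of affine spaces. So the right
hand term is $IH^2(\CC^{n+1},\TT_\QQ)$. The connected group $\CC^*$ acts trivially on it. But since
$-1\in\Gamma$, the element $-1\in\CC^*$ acts as the identity on $\CC^{n+1}$ and as $-1$ on $\TT$.
The right hand term is therefore zero, and $\dim H\le n+2$. \qed

\medskip
The next statement refines the observation of Koll\'ar, reported in \cite{LLX}, that the variety
constructed there is singular. Let $k$ be the largest of the $k_i$.

\begin{prop}\label{index}
Let $X'\ra X_m$ be a $\QQ$-factorial terminalization. The pull-back of $\cO_B(1)$ is a Weil divisor
class on $X'$ whose Cartier index is the least common multiple of $1,2,\ldots,k$.
\end{prop}

\proof A Lagrangian fibration of a projective symplectic variety is equidimensional \cite{Schw}. So
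the preimage of $B-B_1$ in $X'$ has codimension at least two, and the pull-back is a well defined
Weil divisor class. It is represented by the divisor $P$ of a coordinate $y$ of weight one. If $r$
is a multiple of $1,\ldots,k$, then $\cO_B(r)$ is invertible and $rP$ is Cartier.

Conversely, let $w\le k$. Some coordinate of $B$ has weight $w$, and it defines a chart
$\CC^g/\mu_w$. Let $X''$ be the normalization of the main component of $X'\times_B\CC^g$. The zero
section is a $\mu_w$-equivariant rational map from $\CC^g$ to $X''$. After blowing up the origin, it
induces an equivariant rational map from $\PP^{g-1}$ to the fiber of $X''$ over the origin. For a
finite abelian group, the existence of a smooth fixed point on the source of an equivariant
rational map implies that of a fixed point on a proper target (\cite{KS}, Proposition A.2). So
$\mu_w$ fixes a point $x$ of $X''$.

If $rP$ has a local equation $\phi$ at the image of $x$, then $y^r/\phi$ is a unit near $x$. The
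group $\mu_w$ acts on this unit by the $r$-th power of a faithful character. Evaluating at $x$, we
see that $w$ divides $r$. \qed

\medskip
In particular $X'$ is singular as soon as $k>1$. By the results of Namikawa \cite{Nam}, $X_m$ then
has no smoothing, and is not birational to a smooth projective symplectic variety. Putting together
Propositions \ref{compact}, \ref{H2} and \ref{index}, we obtain our main result.

\begin{theo}\label{main}
Let $\Gamma$ be an arithmetic group of type $O(2,n)$ as in \S 2, with $n\ge 3$. Suppose that its
algebra of modular forms, possibly with poles on an arrangement satisfying Looijenga's condition, is
freely generated in weights $k_0,\ldots,k_n$. Then for every $m\in Y_0$, the family of Jacobians of
the lines through $m$ is birational to a $\QQ$-factorial irreducible symplectic variety $X_m$ of
dimension $2(k_0+\cdots+k_n-2)$, with a Lagrangian fibration over the weighted projective space $B$.
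Moreover:
\begin{enumerate}
\item For $m$ very general, the transcendental part of $H^2(X_m,\QQ)$ is $\Lambda_m$, and
$b_2(X_m)\ge n+4$, with equality if all the weights are even.
\item If some weight is greater than one, $X_m$ has neither a smoothing nor a smooth projective
symplectic birational model.
\end{enumerate}
\end{theo}

The seventeen rows of the table in \S 3.1 have distinct invariants, so they give seventeen distinct
locally trivial deformation types. For each of them, by the local Torelli theorem of \cite{BL}, the
locally trivial deformations of the very general $X_m$ that preserve its two divisor classes are
parameterized by an open subset of the symmetric domain on which $\Gamma$ acts.

\end{document}
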